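\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathrm M}

\begin{document}

\title[Compression of linear groups]{Quantitative property A and the Lebesgue compression of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every finitely generated linear group is shown to have positive compression in every Lebesgue sequence space. The exponent is at least $1/(\kappa+1)$, where $\kappa$ is the Kronecker dimension of the field generated by the matrix entries. The order of this bound is optimal, since universal lattices have Hilbert compression at most $1/\kappa$. As an application, the number of variables is shown to be a coarse invariant of the groups $SL_n(\Z[t_1,\dots,t_d])$, $n\ge3$.
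\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and organization of the article}\ \\
In \cite{Ba}, Baudier used property A as a quantitative tool: the compression of the embedding into $\ell_p$ that it provides is governed by the radii of the sets which witness it. He observed that the radius of a F\o lner set is at least of the order of the logarithm of its volume, and he called for a closer study of these radii. In this paper radii are bounded \emph{from above} in terms of volumes, and the bound is applied to linear groups. Definitions are gathered in Section \ref{notation}.

\medskip

Guentner, Higson and Weinberger \cite{GHW} proved that every finitely generated linear group has property A, and hence embeds coarsely into Hilbert space. Their theorem gives no rate, and property A alone cannot give one, since there are amenable groups of compression zero \cite{Au}. Rates are known for particular families. The Hilbert compression equals $1$ for polycyclic groups and uniform lattices in connected Lie groups \cite{Te}, and for groups of finite Assouad--Nagata dimension \cite{Ga}. It equals $2/3$ for $\Z\wr\Z$ \cite{ANP} and $1/2$ for $\Z\wr\Z^2$ \cite{NP}. For amenable groups, Gournay \cite{Go} derived lower bounds from return probabilities. We are not aware of any earlier lower bound valid for all finitely generated linear groups.

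There are two difficulties. First, the word metric of a linear group can be very far from any metric read off the matrices. Already in $F_2\times F_2\subset SL_4(\Z)$ there are finitely generated subgroups whose distortion is not bounded by any recursive function (see \cite{OS}). Second, over a transcendental extension of $\Q$, infinitely many archimedean places are involved in \cite{GHW}.

\medskip

The \emph{Kronecker dimension} of a finitely generated field $K$ is its transcendence degree over the prime field, increased by one if $K$ has characteristic zero. Our main result is the following.

\begin{theorem}\label{main}
Let $G\le GL_n(K)$ be an infinite finitely generated group, where $K$ is a finitely generated field of Kronecker dimension $\kappa$. For every $1\le p<\infty$ there is a map $F\colon G\to\ell_p$ such that
$$\frac{d_G(x,y)^{1/(\kappa+1)}}{\log^3 d_G(x,y)}\lesssim_l\|F(x)-F(y)\|_p\lesssim d_G(x,y).$$
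Moreover, $\alpha_Y(G)\ge 1/(\kappa+1)$ for every infinite-dimensional Banach space $Y$.
\end{theorem}

This covers every infinite finitely generated linear group, since the entries of such a group generate a finitely generated field. In particular, all infinite finitely generated subgroups of $GL_n(\overline{\Q})$ have compression at least $1/2$, whatever their distortion.

The dependence on $\kappa$ cannot be removed. For $n\ge3$, the Hilbert compression of $SL_n(\Z[t_1,\dots,t_d])$ lies between $1/(d+2)$ and $1/(d+1)$, and this group does not embed coarsely into any finitely generated linear group over a field of smaller Kronecker dimension (Theorem \ref{universal}).

\medskip

The article is organized as follows. Section 2 introduces a volume form of property A which is insensitive to distortion, and converts it into embeddings. The exponential weights used there are a variant of a classical device for cutting graphs into pieces of small diameter \cite{LS}.

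Section 3 proves that linear groups have this property. The use of valuations and triangular matrices comes from \cite{AS,GHW,GTY}. What is added is a counting argument, and the replacement of all the archimedean places by a single approximate valuation, the Mahler measure.

Section 4 is devoted to upper bounds. The Fourier argument there is in the spirit of \cite{KN,Au}. The invariant it leads to is modelled on separation and Poincar\'e profiles \cite{BST,HMT}.

\subsection{Notation and terminology}\label{notation}\ \\
Every group $G$ carries a finite symmetric generating set $S$, the word length $|\cdot|$ and the metric $d_G(x,y)=|x^{-1}y|$. Balls are denoted $B(x,r)$.

Constants written $C$, $O(\cdot)$ or $\lesssim$ may depend on $G$, on $S$, on the matrix realization of $G$ and on $p$. They never depend on the points or on the scale parameters $\lambda,\Lambda,L$. As in \cite{Ba}, the symbol $\lesssim_l$ marks an inequality that is asserted for large distances only.

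For a Lipschitz map $F$ from $G$ to a Banach space $Y$, put
$$\rho_F(t)=\inf\{\|F(x)-F(y)\|: d_G(x,y)\ge t\}.$$
The \emph{$Y$-compression} $\alpha_Y(G)$, introduced in \cite{GK}, is the supremum of the numbers $\alpha\ge0$ such that $t^\alpha\lesssim_l\rho_F(t)$ for some Lipschitz $F$.

A map between groups is \emph{regular} if it is Lipschitz and its fibers have bounded cardinality. Inclusions of finitely generated subgroups and coarse embeddings are regular. Finally, $e_{ij}(a)$ denotes an elementary matrix.

\section{Quantitative embeddings from colorings}

\subsection{Colorings of controlled growth}\ \\
Suppose that $G$ has been colored. A \emph{$\lambda$-chain of length $L$} is a sequence $x_0,\dots,x_L$ of points of the same color with $d_G(x_{i-1},x_i)\le\lambda$ for all $i$. Repetitions are allowed.

Let $\nu\ge1$. We say that $G$ has \emph{property $(P_\nu)$} if there are $k$ and $C$ such that, for every integer $\lambda\ge1$, the group has a coloring with $k$ colors satisfying
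\begin{equation}\label{P}
\#\{\text{endpoints of $\lambda$-chains of length $L$ starting at $x$}\}\le(L+1)^{C\lambda^\nu}
\end{equation}
for all $x\in G$ and $L\ge1$. The endpoints are only counted, and nothing is said about their distance from $x$. This is what makes the property hereditary.

\begin{lemma}\label{regular}
If $H$ has $(P_\nu)$ and there is a regular map $G\to H$, then $G$ has $(P_\nu)$.
\end{lemma}

\begin{proof}
Let the map be $a$-Lipschitz, with $a$ a positive integer, and let its fibers have at most $b$ points. Pull back the coloring of $H$ at scale $a\lambda$. The left side of \eqref{P} is then at most $b(L+1)^{C(a\lambda)^\nu}$.
\end{proof}

\subsection{Constructing the fundamental maps}

\begin{lemma}\label{fundamental}
Suppose that $G$ has $(P_\nu)$, and let $1\le p<\infty$. For every integer $\lambda\ge2$ there are nonnegative vectors $\xi_x\in\ell_p(G\times\{1,\dots,k\})$, $x\in G$, such that
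\begin{enumerate}
\item $\|\xi_x\|_p\ge1$ and $\|\xi_x-\xi_y\|_p\le 7k\,d_G(x,y)/\lambda$;
\item $\xi_x$ is supported in $B(x,R)\times\{1,\dots,k\}$, where $R\lesssim\lambda^{\nu+1}\log\lambda$;
\item for each $x$, at most $\exp(C\lambda^\nu\log\lambda)$ of the vectors $\xi_y$ have a support meeting that of $\xi_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the coloring at scale $3\lambda$, and let $U$ be a nonempty color class. Put $U^+=\{x:d_G(x,U)\le\lambda\}$. Let $d_U$ be the path metric, possibly infinite, of the subgraph of the Cayley graph induced on $U^+$.

A nearest point map $U^+\to U$ sends paths to $3\lambda$-chains of the same length. Its fibers have at most $\#B(e,\lambda)\le e^{C\lambda}$ points. Since $\nu\ge1$, every $d_U$-ball of integer radius $r\ge1$ therefore has at most $(r+1)^{C_1\lambda^\nu}$ points. Let $R=\lceil C_2\lambda^{\nu+1}\log\lambda\rceil$, with $C_2$ so large that
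\begin{equation}\label{tail}
(R+2)^{C_1\lambda^\nu}e^{-R/\lambda}\le1/\lambda\qquad\text{for all }\lambda\ge2 .
\end{equation}

For $x\in U^+$ define $w_x\in\ell_p(G)$ by
$$w_x(z)=e^{-d_U(x,z)/\lambda}\quad\text{if $z\in U^+$ and $d_U(x,z)\le R$},$$
and $w_x(z)=0$ otherwise. Then $\|w_x\|_p\ge w_x(x)=1$.

Let $x,y\in U^+$ be adjacent. Where $w_x$ and $w_y$ are both positive, $|w_x-w_y|\le\frac2\lambda w_x$. If exactly one of them is positive at $z$, then its value there is $e^{-R/\lambda}$, and $d_U(x,z)\le R+1$. By \eqref{tail},
$$\|w_x-w_y\|_p\le\tfrac2\lambda\|w_x\|_p+\tfrac1\lambda\le\tfrac3\lambda\|w_x\|_p .$$
The normalizations of $w_x$ and $w_y$ are thus at distance at most $6/\lambda$. Set
$$\xi^U_x=\Big(1-\frac{d_G(x,U)}{\lambda}\Big)\frac{w_x}{\|w_x\|_p}\quad\text{for }x\in U^+,\qquad \xi_x^U=0\quad\text{otherwise}.$$
If $x\in U^+$ has a neighbor outside $U^+$, then $d_G(x,U)=\lambda$ and $\xi^U_x=0$. Hence $\xi^U$ is $7/\lambda$-Lipschitz on $G$.

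Let $\xi_x=\bigoplus_U\xi^U_x$. The summand indexed by the color of $x$ has norm $1$, which gives (1). Assertion (2) holds because $d_G\le d_U$. If the supports of $\xi_x$ and $\xi_y$ meet, then $d_U(x,y)\le2R$ for some $U$. This leaves at most $k(2R+1)^{C_1\lambda^\nu}$ choices for $y$, which gives (3).
\end{proof}

\begin{proposition}\label{embedding}
If an infinite group $G$ has $(P_\nu)$, then the conclusions of Theorem \ref{main} hold for $G$, with $\nu$ in place of $\kappa$.
\end{proposition}

\begin{proof}
Let $\xi^{(j)}$ and $R_j\le Cj2^{j(\nu+1)}$ be given by Lemma \ref{fundamental} for $\lambda=2^j$. Define, in the $\ell_p$-sum of the target spaces,
$$F(x)=\bigoplus_{j\ge1}\frac{2^j}{j^2}\big(\xi^{(j)}_x-\xi^{(j)}_e\big).$$
This map is well defined and Lipschitz, because $\sum j^{-2}<\infty$.

Let $t=d_G(x,y)$ be large, and take the largest $j$ with $2Cj2^{j(\nu+1)}<t$. Then $j\lesssim\log t$ and $2^j\gtrsim(t/\log t)^{1/(\nu+1)}$. The vectors $\xi_x^{(j)}$ and $\xi_y^{(j)}$ have disjoint supports, so
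$$\|F(x)-F(y)\|_p\ge 2^j/j^2\gtrsim t^{1/(\nu+1)}/\log^3t .$$

For the last assertion take $p=2$. The metric space $F(G)$ is locally finite. By Dvoretzky's theorem its finite subsets embed into $Y$ with distortion at most $2$. Ostrovskii \cite{Os} proved that a locally finite metric space whose finite subsets embed into $Y$ with uniformly bounded distortion embeds bi-Lipschitzly into $Y$. It remains to compose $F$ with such an embedding.
\end{proof}

\section{Coarse deformation of linear groups}

\subsection{Approximate valuations}\ \\
A \emph{gauge} on a field $K$ is a homomorphism $\gamma\colon K^*\to(\mathbb R,+)$, extended by $\gamma(0)=-\infty$. For a matrix $x$, put $\gamma(x)=\max_{i,j}\gamma(x_{ij})$. Three kinds of gauges will be used.

\medskip

\noindent(a) \emph{Ultrametric gauges}, for which $\gamma(a+b)\le\max\{\gamma(a),\gamma(b)\}$.

\medskip

\noindent(b) \emph{The Mahler gauge} $\gamma=\log\M$ on $\Q(t_1,\dots,t_d)$, $d\ge0$. Here $\log\M(a)$ is the average of $\log|a|$ over the torus $|t_1|=\dots=|t_d|=1$. Let $\|P\|_1$ be the sum of the absolute values of the coefficients of a polynomial $P$, and let $\deg P$ be its total degree. Mahler's inequalities \cite{Ma} give
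\begin{equation}\label{mahler}
\M(P)\le\|P\|_1\le2^{d\deg P}\,\M(P).
\end{equation}
Let $\delta(a)$ be the least $D$ such that $a$ is a quotient of two polynomials of degree at most $D$. Then $\delta(a\pm b)$, $\delta(ab)$ and $\delta(a/b)$ are at most $\delta(a)+\delta(b)$. Applying \eqref{mahler} to the numerator of $P/Q+P'/Q'=(PQ'+P'Q)/QQ'$ yields
\begin{equation}\label{defect}
\gamma(a+b)\le\max\{\gamma(a),\gamma(b)\}+1+d\big(\delta(a)+\delta(b)\big).
\end{equation}

\medskip

\noindent(c) \emph{The gauge} $\gamma=\log|\cdot|$ \emph{on} $\C$, for which $\gamma(a+b)\le\max\{\gamma(a),\gamma(b)\}+1$.

\medskip

By \eqref{defect}, the Mahler gauge is ultrametric up to an error $O(\Lambda)$ on rational functions of degree $O(\Lambda)$. The next lemma shows that along a suitable chain of length $L$ this error is paid only $O(\log(L+1))$ times.

\begin{lemma}\label{chains}
Let $\gamma$ be one of these gauges, let $\Lambda\ge1$ and let $X\subset GL_n(K)$. In case {\rm(b)}, assume that $\delta(x_{ij})\le\Lambda$ for all $x\in X$ and all $i,j$. Call $x,y\in X$ \emph{close} if $\gamma(x^{-1}y)\le\Lambda$ and $\gamma(y^{-1}x)\le\Lambda$.

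Then $X$ has a coloring with $2^n$ colors and the following property. If $L\ge1$, the points $x_0,\dots,x_L$ have the same color, and consecutive ones are close, then
$$\gamma(x_0^{-1}x_L)\le\begin{cases}C\Lambda&\text{in case {\rm(a)}},\\ C\Lambda\log(L+1)&\text{in cases {\rm(b)} and {\rm(c)}}.\end{cases}$$
The constant depends only on $n$, and on $d$ in case {\rm(b)}.
\end{lemma}

\begin{proof}
Put $\Delta=0$ in case (a), and $\Delta=\Lambda$ otherwise. Every scalar considered below is obtained from the entries of at most three elements of $X$ by a number of field operations bounded in terms of $n$. In case (b) it therefore satisfies $\delta=O(\Lambda)$. So in all cases the gauge of a sum exceeds the largest gauge of its terms by at most $O(\Delta)$. In particular, $\gamma(yz)\le\gamma(y)+\gamma(z)+O(\Delta)$ for the matrices that occur.

\smallskip

\emph{Triangular form.} Given $x\in X$, choose an entry of largest gauge in the first row. Clear the column below it by subtracting multiples of that row. Repeat with the new second row, and so on. This gives
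$$x=u_xa_xh_x,$$
where $u_x$ is lower unitriangular and $a_x$ is the diagonal matrix of pivots. The matrix $h_x$ is upper unitriangular up to a permutation of its columns, and $\gamma(h_x)\le0$. Since $\det h_x=\pm1$, Cramer's rule gives $\gamma(h_x^{-1})\le O(\Delta)$.

For $x,y\in X$ put
$$T(x,y)=a_x^{-1}u_x^{-1}u_ya_y=h_x\,(x^{-1}y)\,h_y^{-1}.$$
The second expression shows that
\begin{equation}\label{T}
|\gamma(T(x,y))-\gamma(x^{-1}y)|\le O(\Delta).
\end{equation}
The first shows that $T(x,y)$ is lower triangular, with the same diagonal as $a_x^{-1}a_y$.

\smallskip

\emph{The coloring.} Let $\tau_i(x)$ be the gauge of the $i$-th diagonal entry of $a_x$. If $x$ and $y$ are close, then \eqref{T}, applied to $(x,y)$ and to $(y,x)$, gives $|\tau_i(x)-\tau_i(y)|\le C_1\Lambda$. Color $x$ by the parities of the $n$ integers $\lfloor\tau_i(x)/(C_1\Lambda)\rfloor$.

For close points these integers differ by at most $1$. They are therefore equal when the colors agree. Along a sequence as in the statement, it follows that
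\begin{equation}\label{band}
|\tau_i(x_r)-\tau_i(x_s)|\le C_1\Lambda\qquad\text{for all }i,r,s.
\end{equation}

\smallskip

\emph{Products of unitriangular matrices.} Put $a=a_{x_0}$ and
$$N(r,s)=a^{-1}u_{x_r}^{-1}u_{x_s}a=(a^{-1}a_{x_r})\,T(x_r,x_s)\,(a_{x_s}^{-1}a).$$
These matrices are lower unitriangular, and $N(r,s)N(s,t)=N(r,t)$. By \eqref{T} and \eqref{band},
\begin{equation}\label{N}
|\gamma(N(r,s))-\gamma(x_r^{-1}x_s)|\le O(\Lambda).
\end{equation}

For a lower unitriangular matrix $N$, let $\sigma(N)$ be the least $\sigma\ge0$ such that $\gamma(N_{ij})\le(i-j)\sigma$ for all $i\ge j$. Then $\sigma(N)\le\gamma(N)\le n\sigma(N)$. In a product $NN'$, the term $N_{il}N'_{lj}$ has gauge at most $(i-j)\max\{\sigma(N),\sigma(N')\}$. Therefore
$$\sigma(N(r,t))\le\max\{\sigma(N(r,s)),\sigma(N(s,t))\}+O(\Delta).$$
By \eqref{N}, we have $\sigma(N(r-1,r))=O(\Lambda)$ for every $r$. Repeated bisection of the interval $[0,L]$ gives
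$$\sigma(N(0,L))\le O(\Lambda)+O(\Delta)\lceil\log_2L\rceil .$$
One more application of \eqref{N} completes the proof.
\end{proof}

\subsection{Colorings of linear groups}\ \\
Theorem \ref{main} follows from Proposition \ref{embedding} and the next result. Note that $\kappa=0$ forces $K$, and hence $G$, to be finite.

\begin{theorem}\label{linear}
Let $K$ be a finitely generated field of Kronecker dimension $\kappa\ge1$. Every finitely generated subgroup $G$ of $GL_n(K)$ has property $(P_\kappa)$.
\end{theorem}

\begin{proof}
The field $K$ is a finite extension of a purely transcendental extension of its prime field. After restricting scalars and enlarging $n$, we may assume that $K$ is the fraction field of
$$A=\F_q[t_1,\dots,t_d]\ \ (q\text{ prime},\ \kappa=d)\qquad\text{or}\qquad A=\Z[t_1,\dots,t_d]\ \ (\kappa=d+1).$$
Choose $f\in A\setminus\{0\}$ such that $fs$ has entries in $A$ for every $s\in S$. Then $G\le GL_n(A[1/f])$. Fix an integer $\lambda\ge1$.

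\smallskip

\emph{Step 1: bounding denominators and degrees.} The ring $A$ is factorial. Consider the following finitely many ultrametric gauges: $-\operatorname{ord}_\pi$ for each prime factor $\pi$ of $f$ in $A$, and $P/Q\mapsto\deg P-\deg Q$. Each is subadditive on products of matrices, so it satisfies $\gamma(g)\le C|g|$.

Apply Lemma \ref{chains} to each of these gauges, with $X=G$ and $\Lambda=C\lambda$. Let $c_1$ be the product of the resulting colorings. Its number of colors does not depend on $\lambda$. Call a maximal set connected by $\lambda$-chains for $c_1$ a \emph{component}.

There is an integer $m=O(\lambda)$ such that $\gamma(x^{-1}y)\le m$ for all these gauges, whenever $x$ and $y$ lie in the same component. For such $x$ and $y$,
\begin{equation}\label{poly}
f^mx^{-1}y\ \text{ has entries in $A$, of degree at most }D:=m(1+\deg f).
\end{equation}
Indeed, these entries lie in $A[1/f]$ and have nonnegative order at each prime factor of $f$.

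If $A=\F_q[t_1,\dots,t_d]$, there are at most $q^{n^2(D+1)^d}\le e^{C\lambda^d}$ such matrices. Hence \eqref{P} holds with $\nu=d$, and the proof is complete in positive characteristic.

\smallskip

\emph{Step 2: bounding coefficients.} Let $A=\Z[t_1,\dots,t_d]$ and $\gamma=\log\M$. The matrix $f^{|g|}g$ is a product of $|g|$ matrices of the form $fs$. Its entries thus have $\|\cdot\|_1$-norm at most $C^{|g|}$. By \eqref{mahler} and the multiplicativity of $\M$, we again have $\gamma(g)\le C|g|$.

Choose a point $z$ in each component $Z$. By \eqref{poly}, the entries of the elements of $X=z^{-1}Z$ satisfy $\delta\le D$. Apply case (b) of Lemma \ref{chains} to $X$, with $\Lambda=\max\{D,C\lambda\}$, and transport the coloring to $Z$. Doing this in every component, with the same $2^n$ colors, defines a coloring $c_2$ of $G$.

Consider a $\lambda$-chain of length $L$ from $x$ to $y$ for the product coloring $(c_1,c_2)$. It stays in one component. So \eqref{poly} holds, and $\gamma(x^{-1}y)\le C\lambda\log(L+1)$. By \eqref{mahler}, the coefficients of the entries of $f^mx^{-1}y$ are integers of absolute value at most
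$$2^{dD}\,\M(f)^m\,(L+1)^{C\lambda}\le(L+1)^{C'\lambda}.$$
There are at most $n^2(D+1)^d\lesssim\lambda^d$ coefficients. Given $x$, there are therefore at most $(L+1)^{C''\lambda^{d+1}}$ possibilities for $y$.
\end{proof}

\subsection{Applications}\ \\
A group has \emph{finite Assouad--Nagata dimension} if there are $k$ and $C$ such that, for every $\lambda\ge1$, it has a coloring with $k$ colors in which all $\lambda$-chains have diameter at most $C\lambda$. Hyperbolic groups and mapping class groups have this property, because they embed quasi-isometrically into finite products of trees \cite{BDS,Hu}.

\begin{corollary}\label{half}
Let $G$ be infinite and finitely generated. Then $\alpha_Y(G)\ge1/2$ for every infinite-dimensional Banach space $Y$ in each of the following cases:
\begin{enumerate}
\item $G\le GL_n(\overline\Q)$;
\item $G$ is a discrete subgroup of $GL_n(\C)$;
\item $G$ admits a regular map into a group of finite Assouad--Nagata dimension. This includes all subgroups of hyperbolic groups and of mapping class groups.
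\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition \ref{embedding} it suffices to check $(P_1)$. Case (1) is covered by Theorem \ref{linear}.

In case (2), use case (c) of Lemma \ref{chains} with $\Lambda=C\lambda$. If a $\lambda$-chain of length $L$ joins $x$ to $y$, then the entries of $x^{-1}y$ and of its inverse are bounded by $T=(L+1)^{C\lambda}$. The set of matrices with this property has Haar measure at most $T^C$. By discreteness, the translates by $G$ of a small neighborhood of the identity are disjoint. So this set contains at most $T^{C'}$ elements of $G$.

In case (3), the target group has $(P_1)$ because its balls grow at most exponentially. Apply Lemma \ref{regular}.
\end{proof}

The \emph{radial F\o lner function} $R\text{\o}l_G(N)$ of \cite{Ba} is the least radius of a ball around $e$ containing a nonempty set $E$ with $\#(E\triangle gE)\le\#E/(N\log^2N)$ for all $|g|\le N$.

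\begin{corollary}
If $G$ is as in Theorem \ref{main} and is amenable, then
$$R\text{\rm\o}l_G(N)\lesssim N^{2\kappa+2}(\log N)^{2\kappa+3}\qquad(N\ge2).$$
\end{corollary}

\begin{proof}
Take $p=1$ in Lemma \ref{fundamental}, sum over the colors and normalize. This gives probability measures $\zeta_x$ on $B(x,R)$ with $\|\zeta_x-\zeta_y\|_1\lesssim d_G(x,y)/\lambda$.

Let $\mathfrak m$ be a right-invariant mean on $G$, and put $\mu(z)=\mathfrak m_x\,\zeta_x(xz)$. Then $\mu$ is a probability measure on $B(e,R)$. Since $\mu(s^{-1}z)=\mathfrak m_x\,\zeta_{xs}(xz)$, we get $\sum_{s\in S}\|\mu-s\mu\|_1\lesssim1/\lambda$. Some nonempty superlevel set $E$ of $\mu$ therefore satisfies $\sum_s\#(E\triangle sE)\lesssim\#E/\lambda$. Hence $\#(E\triangle gE)\lesssim|g|\,\#E/\lambda$ for all $g$. Take $\lambda=\lceil CN^2\log^2N\rceil$.
\end{proof}

\section{Upper bounds on the compression}

Throughout this section, either $A=\F_q[t_1,\dots,t_d]$ with $q$ prime and $\kappa=d\ge1$, or $A=\Z[t_1,\dots,t_d]$ and $\kappa=d+1$. In the second case we put $t_\kappa=3$.

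\subsection{Products of polynomials in one variable}\ \\
Define polynomials by $U_{-1}=0$, $U_0=1$ and $U_{j+1}(t)=tU_j(t)-U_{j-1}(t)$. Thus $U_j$ is monic of degree $j$. For $L\ge1$ consider the random element
$$v_L=\prod_{i=1}^\kappa\ \sum_{j=0}^{L-1}\varepsilon_{ij}U_j(t_i)\in A,$$
where the $\varepsilon_{ij}$ are independent and uniform in $\{0,1\}$.

\begin{lemma}\label{characters}
There are sets $W_L\subset A$ with $2^{L^\kappa/2}\le\#W_L<\infty$ such that, for every character $\chi$ of $(A,+)$ and every $w\in W_L$,
$$|1-\chi(w)|^2\le C\,\E|1-\chi(v_L)|^2 .$$
\end{lemma}

\begin{proof}
For $\mathbf j\in\{0,\dots,L-1\}^\kappa$ put $u_{\mathbf j}=\prod_iU_{j_i}(t_i)$, and let $\eta=\max_{\mathbf j}|1-\chi(u_{\mathbf j})|$. Fix an index $\mathbf j$ at which the maximum is attained.

For $I\subset\{1,\dots,\kappa\}$, let $v_I$ be obtained from $v_L$ by flipping the bits $\varepsilon_{i,j_i}$, $i\in I$. Each $v_I$ has the same law as $v_L$, and $\sum_I(-1)^{\#I}v_I=\pm u_{\mathbf j}$. Hence $\eta\le2^\kappa\,\E|1-\chi(v_L)|$. It remains to choose $W_L$ so that $|1-\chi(w)|\lesssim\eta$ on it.

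In characteristic $q$, let $W_L$ be the linear span of the $u_{\mathbf j}$, which has $q^{L^\kappa}$ elements. Either $\chi$ is trivial on $W_L$, or $\eta\ge|1-e^{2\pi i/q}|$. The bound holds in both cases.

In characteristic zero, the $L^d$ elements $u_{\mathbf j}$ with $j_\kappa=0$ are linearly independent. Let $W_L$ consist of their combinations with integer coefficients in $[0,2^{L/2}]$. We may assume that $\eta<1$.

Let $u$ be one of these $L^d$ elements, and write $\chi(u)=e^{i\theta}$ with $|\theta|\le\pi$. The integers $b_l=U_l(3)$ satisfy $b_0=1$ and $2b_l\le b_{l+1}\le3b_l$. For $l<L$ we have $|1-e^{ib_l\theta}|\le\eta<1$, so $b_l\theta$ is at distance less than $\pi/3$ from $2\pi\Z$. By induction on $l$, it follows that $|b_l\theta|<\pi/3$. Consequently $2^{L-1}|\theta|\le|b_{L-1}\theta|\le2\eta$. For $w\in W_L$ this gives
$$|1-\chi(w)|\le L^d\,2^{L/2}\cdot4\eta\,2^{-L}\lesssim\eta .\qedhere$$
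\end{proof}

\begin{proposition}\label{obstruction}
Let $G$ be finitely generated, and let $\iota\colon(A,+)\to G$ be an injective homomorphism. Suppose that $|\iota(v)|\lesssim L$ for every value $v$ of $v_L$. Then
\begin{enumerate}
\item $\alpha_{\ell_p}(G)\le1/\kappa$ for $1\le p\le2$;
\item $G$ does not have $(P_\nu)$ for any $1\le\nu<\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Phi$ be a Lipschitz map from $G$ to a Hilbert space, and let $\mathfrak m$ be an invariant mean on $A$. The function
$$\psi(a)=\mathfrak m_x\|\Phi(\iota(x+a))-\Phi(\iota(x))\|^2$$
is symmetric, negative definite, and vanishes at $0$. By the theorems of Schoenberg and Bochner, for each $s>0$ there is a probability measure $\mu_s$ on the dual group of $A$ such that
$$1-e^{-s\psi(a)}=\tfrac12\int|1-\chi(a)|^2\,d\mu_s(\chi).$$
Integrate the inequality of Lemma \ref{characters} against $\mu_s$, divide by $s$, and let $s\to0$. This gives
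\begin{equation}\label{poincare}
\psi(w)\le C\,\E\psi(v_L)\qquad(w\in W_L).
\end{equation}

(1) Let $F\colon G\to\ell_p$ be Lipschitz. For $p\le2$ the kernel $\|a-b\|_p^p$ is the square of a Hilbertian distance \cite[Chapter 8]{BL}. So we may choose $\Phi$ with $\|\Phi(x)-\Phi(y)\|^2=\|F(x)-F(y)\|_p^p$. Then \eqref{poincare} yields $\rho_F(|\iota(w)|)\lesssim L$ for all $w\in W_L$. Balls in $G$ grow at most exponentially, so some $w\in W_L$ has $|\iota(w)|\ge cL^\kappa$, with $c>0$ independent of $L$. Thus $\rho_F(cL^\kappa)\lesssim L$.

(2) Suppose that $G$ has $(P_\nu)$. Let $\Phi=\xi$ be given by Lemma \ref{fundamental}, with $p=2$ and $\lambda=C_0L$. If the integer $C_0$ is large enough, \eqref{poincare} gives $\psi\le1$ on $W_L$ for every $L$.

For large $L$ we have $\exp(C\lambda^\nu\log\lambda)\le\#W_L/4$. By Lemma \ref{fundamental}(3), for each $x\in A$, at least three quarters of the vectors $\xi_{\iota(x+w)}$, $w\in W_L$, are then orthogonal to $\xi_{\iota(x)}$. All these vectors have norm at least $1$. So the average of $\psi$ over $W_L$ is at least $3/2$, a contradiction.
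\end{proof}

\subsection{Universal lattices}\ \\
For $n\ge3$, Suslin \cite{Su} proved that $SL_n(A)$ is generated by elementary matrices. The commutator relations between these matrices then show that it is finitely generated.

\begin{theorem}\label{universal}
Let $n\ge3$ and $1\le p\le2$. Then
$$\frac1{\kappa+1}\le\alpha_{\ell_p}(SL_n(A))\le\frac1\kappa .$$
Moreover, $SL_n(A)$ admits no regular map, and hence no coarse embedding, into a finitely generated linear group over a field of Kronecker dimension less than $\kappa$.

In particular, if $SL_n(\Z[t_1,\dots,t_d])$ embeds coarsely into $SL_{n'}(\Z[t_1,\dots,t_{d'}])$, with $n,n'\ge3$, then $d\le d'$.
\end{theorem}

\begin{proof}
The lower bound is Theorem \ref{main}. We check the hypothesis of Proposition \ref{obstruction} for $\iota=e_{13}$, using Horner's scheme as in \cite{LMR}. Work in the subgroup $A^2\rtimes SL_2(A)$ of $SL_3(A)$, where $\binom ab$ stands for $e_{13}(a)e_{23}(b)$. The matrix
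$$B=\begin{pmatrix}t_i&-1\\1&0\end{pmatrix}\qquad\text{satisfies}\qquad B^j\binom10=\binom{U_j(t_i)}{U_{j-1}(t_i)}.$$
For $\varepsilon_j\in\{0,1\}$, consider the word
$$e_{13}(\varepsilon_0)\,B\,e_{13}(\varepsilon_1)\,B\cdots B\,e_{13}(\varepsilon_{L-1})\,B^{1-L}.$$
It has length $O(L)$, and it represents a vector with first coordinate $P=\sum_j\varepsilon_jU_j(t_i)$. Its commutator with $e_{21}(1)$ is $e_{23}(\pm P)$, so $|e_{23}(P)|\lesssim L$.

Conjugation by signed permutation matrices shows that the lengths of the matrices $e_{ij}(\pm a)$, $i\ne j$, differ from one another by $O(1)$. Using the relation $[e_{12}(a),e_{23}(b)]=e_{13}(ab)$ a total of $\kappa-1$ times, we get $|e_{13}(v_L)|\lesssim L$.

The upper bound is now Proposition \ref{obstruction}(1). A linear group over a field of Kronecker dimension $\nu<\kappa$ is finite if $\nu=0$, and has $(P_\nu)$ otherwise, by Theorem \ref{linear}. Lemma \ref{regular} and Proposition \ref{obstruction}(2) therefore exclude a regular map into such a group.
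\end{proof}

\subsection{Examples}\ \\
The first example shows that the value $1/\kappa$ occurs. The second shows that $1/(\kappa+1)$ cannot be replaced by $1/\kappa$ in Theorem \ref{main}.

\begin{example}\label{triangular}
Let $T_d$ be the solvable group of upper triangular matrices of size $d+1$ over $\F_q[t_1^{\pm1},\dots,t_d^{\pm1}]$ whose diagonal entries are monomials with coefficient $1$. Then $\alpha_{\ell_p}(T_d)=1/d$ for $1\le p\le2$.

Conjugating $e_{ij}(1)$ by diagonal matrices shows that $|e_{ij}(P)|$ is at most a constant times the length of any closed path in $\Z^d$ that visits $0$ and all the exponents of $P$. Thus $|e_{i,i+1}(P)|\lesssim L$ if $P\in\F_q[t_i]$ has degree less than $L$. An iterated commutator gives $|e_{1,d+1}(v_L)|\lesssim L$, and Proposition \ref{obstruction} yields the upper bound.

For the lower bound, take $f=t_1\cdots t_d$ in \eqref{poly}. If $x$ and $y$ lie in one component, then $x^{-1}y$ is the product of a diagonal matrix and of $d(d+1)/2$ elementary matrices, all with exponents of size $O(\lambda)$. So components have diameter $O(\lambda^d)$. In the proof of Lemma \ref{fundamental} we may then replace $w_x$ by the Dirac mass at a fixed point of the $d_U$-connected component of $x$. This gives $R\lesssim\lambda^d$, and the proof of Proposition \ref{embedding} gives compression at least $1/d$.
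\end{example}

\begin{example}\label{fiber}
Let $F_2$ be free on $a$ and $b$. Let $H\le F_2\times F_2\le SL_4(\Z)$ be generated by $(a,a)$, $(b,b)$ and $([a,b],1)$. Then $1/2\le\alpha_{\ell_2}(H)\le5/6$.

The lower bound is Corollary \ref{half}. For the upper bound, put $c=[a^m,b^m]$. The identities
$$[a,b^m]=\prod_{j=0}^{m-1}b^j[a,b]b^{-j},\qquad c=\prod_{i=1}^{m}a^{m-i}[a,b^m]a^{i-m}$$
show, after telescoping the conjugators, that $(c,1)$ has length $O(m^2)$ in $H$. For $\varepsilon\in\{0,1\}^m$ let
$$g_\varepsilon=(c^{\varepsilon_1}a^m\cdots c^{\varepsilon_m}a^m\,a^{-m^2},\,1)\in H.$$
Changing one bit multiplies $g_\varepsilon$ on the right by $(u,u)^{-1}(c,1)^{\pm1}(u,u)$, where $u$ is a word of length $O(m^2)$. So adjacent vertices of the cube are at distance $O(m^2)$.

An element $(u,v)$ of $H$ defines a closed path $uv^{-1}$ in the square grid. The winding numbers of this path around the unit squares define a $1$-Lipschitz map $H\to\ell_1(\Z^2)$. Hence opposite vertices of the cube are at distance at least $m^3$.

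Enflo's inequality \cite{En} states that, for a cube in Hilbert space, the sum of the squared diagonals is at most the sum of the squared edges. It gives $\rho_F(m^3)\lesssim m^{5/2}$ for every Lipschitz map $F\colon H\to\ell_2$.
\end{example}

\section{Conclusion}

The table collects the estimates obtained for the Hilbert compression. All groups in it are infinite and finitely generated, and $n\ge3$ for the groups $SL_n$. The lower bounds hold in every infinite-dimensional Banach space.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|c|}
\hline
Group & Hilbert compression\\
\hline
linear, over a field of Kronecker dimension $\kappa$ & $\alpha\ge\frac1{\kappa+1}$\\
subgroup of $GL_n(\overline\Q)$, or discrete in $GL_n(\C)$ & $\alpha\ge\frac12$\\
subgroup of a hyperbolic or mapping class group & $\alpha\ge\frac12$\\
$SL_n(\F_q[t_1,\dots,t_d])$, $d\ge1$ & $\frac1{d+1}\le\alpha\le\frac1d$\\
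$SL_n(\Z[t_1,\dots,t_d])$ & $\frac1{d+2}\le\alpha\le\frac1{d+1}$\\
$T_d$ (Example \ref{triangular}) & $\alpha=\frac1d$\\
$H\le F_2\times F_2$ (Example \ref{fiber}) & $\frac12\le\alpha\le\frac56$\\
\hline
\end{tabular}
\end{center}

\medskip

The exponent $\kappa$ in Theorem \ref{linear} is sharp, by Proposition \ref{obstruction} and the proof of Theorem \ref{universal}. The infimum of the Hilbert compression over linear groups of Kronecker dimension $\kappa$ is located here only within $[\frac1{\kappa+1},\frac1\kappa]$. We have not determined its exact value, nor the exact compression of $SL_n(A)$ when $\kappa\ge2$.

\end{document}
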